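\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HL}{{\mathsf T}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Large deviations in zero range process]
{Large deviations of density and current profiles
in $\boldsymbol{U_q(A^{(1)}_n)}$ zero range process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Abstract}\end{center}

We determine the probability of a prescribed history of densities and currents on the Euler scale for the right moving $U_q(A^{(1)}_n)$ zero range process. The result holds for a family of attractive processes with $n$ classes of particles, which also contains the multispecies asymmetric simple exclusion process. On a ring of size $L$, a history with bounded densities has probability $\exp(-LI+o(L))$, where $I$ is the mass of the least measure dominating the entropy productions of the $n$ cumulative densities. For bounded occupancy we obtain a full large deviation principle, whose $n=1$ case is the Jensen--Varadhan conjecture for these models. Integrability is not used.
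\vspace{0.2cm}

\section{Introduction}\label{sec1}

A zero range process (ZRP) is a lattice gas in which any number of particles can sit on a site and the hopping rates are decided by the departure site alone. For such driven systems the role of a free energy is played by the large deviation functional, which tells how unlikely a given macroscopic history of density and current is. This functional is well understood for diffusive systems \cite{KL}. Much less is known for asymmetric systems on the Euler scale, where shocks occur.

The $U_q(A^{(1)}_n)$ ZRP of Kuniba, Mangazeev, Maruyama and Okado \cite{KMMO} is an integrable model with $n$ classes of particles which extends the chipping model of \cite{P}. For $n\ge2$ its stationary state is a matrix product that does not factorize \cite{KO}; see also \cite{ANP}. Kuniba and Mangazeev \cite{KM} computed from it the mean density and current profiles around finitely many first class particles for $n=2$, and left open the regime where both classes are macroscopic. Here we take all $n$ classes macroscopic and ask for the probability of an arbitrary time dependent profile.

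For a single class the answer was proposed by Jensen \cite{J} and Varadhan \cite{V}. Histories of probability $e^{-O(L)}$ should be weak solutions of the hydrodynamic equation, and their cost should be the positive part of their entropy production. For the totally asymmetric simple exclusion process (TASEP) they proved the upper bound. The lower bound was obtained for special profiles \cite{J,V,Vi}, and finally in general by Quastel and Tsai \cite{QT}, who used the determinantal formulas of TASEP. The functional has been applied to the partially asymmetric process (ASEP) and to ZRPs \cite{BD,CGP}, and a one point upper tail for ASEP is known \cite{DZ}. To our knowledge the conjecture has not been proved for either model, and no dynamical result of this kind is available for several classes. For the stationary state of the two class TASEP see \cite{G}.

In this paper we prove the Jensen--Varadhan formula and find its form for any number of classes. The densities of the first $a$ classes, $a=1,\ldots,n$, must all be weak solutions of one scalar conservation law. Each has an entropy production measure, and the cost is the mass of the {\em least upper bound} of their positive parts. So an entropy violating discontinuity shared by several densities is paid for only once. Theorem \ref{th:local} establishes this for every history with bounded densities. Theorem \ref{th:full} gives the full large deviation principle when the occupancy is bounded, in particular for the multispecies ASEP. For ZRPs we do not treat histories with unbounded density, such as those containing a condensate.

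The proof regards the Poisson clocks, rather than the particles, as the object whose large deviations are studied. We condition the clocks near finitely many short segments so that they sustain an entropy violating shock. That time reversal gives the cost of one such shock goes back to \cite{J,V}. Planting a finite network of segments is inspired by the large deviation theory of random metrics \cite{DDV,Ve}. Two points are new. We show that the planted clocks are harmless to all the other classes. We also show that finitely many curves suffice to reproduce any weak solution of finite cost. This replaces the explicit approximation of \cite{QT}, and is related to the structure theory of \cite{DOW1,Mar}.

The paper is arranged as follows. Section \ref{sec2} defines the models and Section \ref{sec3} the rate function. Section \ref{sec4} examines a single discontinuity. The theorems are stated in Section \ref{sec5} and derived in Section \ref{sec6}. Section \ref{sec7} discusses what remains open. Appendix \ref{app} contains the lemmas on scalar conservation laws.

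We write $(z)_m=\prod_{i=0}^{m-1}(1-zq^i)$, $\binom{m}{k}_q=\frac{(q)_m}{(q)_k(q)_{m-k}}$, $|\alpha|=\alpha_1+\cdots+\alpha_n$ and $\T=\R/\Z$. An event is {\em exponentially unlikely} if its probability is at most $e^{-cL}$ for some $c>0$ and all large $L$.

\section{$U_q(A^{(1)}_n)$ zero range process and related models}\label{sec2}

\subsection{The process}
Let $0<q,\mu<1$. In the right moving continuous time $U_q(A^{(1)}_n)$ ZRP (the Markov matrix $H_+$ of \cite{KM}), a site with $\alpha_a$ particles of class $a$ sends a nonzero batch $\beta\le\alpha$ to its right neighbor at the rate
\begin{equation}\label{rate}
q^{\sum_{a<b}(\alpha_a-\beta_a)\beta_b}\,
\frac{\mu^{|\beta|-1}(q)_{|\beta|-1}}{(\mu q^{|\alpha|-|\beta|})_{|\beta|}}
\prod_{a=1}^n\binom{\alpha_a}{\beta_a}_{\!q}.
\end{equation}
These rates can be generated by clocks that do not look at the configuration. For a finite nonempty $A\subset\Z_{\ge1}$ let $\mathrm{inv}(A)$ count the pairs $1\le i<i'$ with $i\notin A$, $i'\in A$, and set $\Lambda(A)=q^{\mathrm{inv}(A)}\mu^{|A|-1}(q)_{|A|-1}$.

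\begin{lemma}\label{le:stack}
List the particles of each site in increasing order of class. Suppose that, for each $A$, at the rate $\Lambda(A)$ the particles whose positions in the list belong to $A$ hop together. Then the resulting rates are (\ref{rate}).
\end{lemma}

\begin{proof}
Let $m=|\alpha|$, $\emptyset\ne A\subset[1,m]$ and $k=|A|$. The sum of $q^{\mathrm{inv}}$ over all sets of size $l$ is $1/(q)_l$. By the $q$-binomial theorem the sets $A'$ with $A'\cap[1,m]=A$ therefore have the total rate
\[
q^{\mathrm{inv}(A)}\sum_{l\ge0}\mu^{k+l-1}(q)_{k+l-1}\frac{q^{(m-k)l}}{(q)_l}
=q^{\mathrm{inv}(A)}\frac{\mu^{k-1}(q)_{k-1}}{(\mu q^{m-k})_k}.
\]
Summing over the $A$ that select $\beta_a$ particles of class $a$ gives (\ref{rate}).
\end{proof}

\subsection{Marks and heights}
We now describe the general setting. Fix a maximal occupancy $\kappa\in\Z_{\ge1}\cup\{\infty\}$. A single class configuration $0\le\sigma_x\le\kappa$ is encoded by an integer {\em height} $H$ with $H(x-1)-H(x)=\sigma_x$. A {\em mark} is a bounded integer valued function $\gamma$ of two occupancies. When it acts at $x$, it moves $\gamma(\sigma_x,\sigma_{x+1})$ particles from $x$ to $x+1$, that is, it adds this number to $H(x)$. The result must again be a configuration. There are countably many marks, and $\gamma$ appears at each site at the rate $\Lambda(\gamma)$, independently. Put $|\Lambda|=\sum_\gamma\Lambda(\gamma)$ and $\|\gamma\|=\sup|\gamma|$.

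\begin{itemize}
\item[(A1)] Under each mark the new occupancies are nondecreasing functions of the old occupancies, and the new heights are nondecreasing functions of the old heights. Moreover $\sum_\gamma\Lambda(\gamma)e^{\lambda\|\gamma\|}<\infty$ for some $\lambda>0$.
\end{itemize}

The process with $n$ classes consists of $n$ configurations $\sigma^{(1)}\le\cdots\le\sigma^{(n)}$ driven by the same marks. The number $\sigma^{(a)}_x$ counts the particles of classes $1,\ldots,a$ at $x$, and $H_a$ denotes the corresponding height. By (A1) the order is preserved. On the ring $\Z_L$ the configurations and marks are extended periodically.

\subsection{Stationary states}
Our remaining assumptions concern one class only. Let $g_m>0$ $(0\le m\le\kappa)$, $G(y)=\sum_mg_my^m$ and $\nu_y(m)=g_my^m/G(y)$.

\begin{itemize}
\item[(A2)] On every ring the product of $\nu_y$ is stationary, and time reversal is equivalent to reflection. That is, in the stationary process $H(x,t)-H(0,0)$ and $H(0,\tau)-H(-x,\tau-t)$, $0\le t\le\tau$, have the same law up to the convention at jump times.
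\item[(A3)] With the degenerate limits included, the mean $\rho$ of $\nu_y$ ranges over $\DD=[0,\kappa]\cap\R$. The current $j=\sum_\gamma\Lambda(\gamma)\,\EE_{\nu_y\otimes\nu_y}\gamma$ is a strictly concave $C^2$ function of $\rho\in\DD$.
\end{itemize}

\begin{example}\label{ex:models}
(i) For the $U_q(A^{(1)}_n)$ ZRP take the marks $\gamma(m,m')=|A\cap[1,m]|$ of Lemma \ref{le:stack}. Both $\gamma$ and $m-\gamma$ are nondecreasing in $m$, and the marks with $\|\gamma\|=k$ have the total rate $c_k=\mu^{k-1}/(1-q^k)$. This gives (A1). For one class, $k$ out of $m$ particles hop at the rate $c_kg_{m-k}/g_m$ with $g_m=(\mu)_m/(q)_m$. Under the product measure the probability flow of each hop equals that of the opposite hop in the reflected process, and the two processes have the same total exit rates. This gives (A2), cf.\ \cite{EMZ}. As in \cite{KM},
\begin{equation}\label{rj}
\rho=\sum_{k\ge1}\frac{(1-\mu^k)y^k}{1-q^k},\qquad
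j=\sum_{k\ge1}\frac{k\mu^{k-1}y^k}{1-q^k}\qquad(0\le y<1).
\end{equation}
Thus $dj/d\rho$ is the average of the strictly decreasing sequence $k\mu^{k-1}/(1-\mu^k)$ with the weights $k(1-\mu^k)y^k/(1-q^k)$. It decreases strictly in $y$, which gives (A3).

(ii) For the multispecies ASEP take $\kappa=1$ and the two marks that replace $H(x)$ by $\min(H(x-1),H(x+1)+1)$ and by $\max(H(x-1)-1,H(x+1))$, with the rates $p_+>p_-\ge0$. Here $\nu_y$ is Bernoulli and $j=(p_+-p_-)\rho(1-\rho)$.

(iii) Consider a ZRP with single hops at a bounded nondecreasing rate $c(m)$, where $c(0)=0<c(1)$. Give the mark $A=\{m\}$ the rate $c(m)-c(m-1)$. Then (A1) and (A2) hold as in (i), and (A3) holds for instance when $c$ is concave \cite{BS}. These models are in general not integrable.
\end{example}

\section{Large deviations: Formulation of the problem}\label{sec3}

Multiplying $\Lambda$ by a constant, we may take the macroscopic time interval to be $[0,1]$. On the ring $\Z_L$ set
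\[
H^L_a(x,t)=L^{-1}H_a(\lfloor Lx\rfloor,Lt),\qquad H^L=(H^L_1,\ldots,H^L_n),
\]
and let $\|\cdot\|$ be the supremum norm on $[0,1]^2$. We assume that the initial configurations are deterministic and that $H^L(\cdot,0)$ converges uniformly on $[0,1]$ to a Lipschitz function $h^0$.

A {\em path} is an $n$-tuple $h=(h_1,\ldots,h_n)$ of Lipschitz functions on $\R\times[0,1]$ such that $h(\cdot,0)=h^0$, each $h_a(x+1,t)-h_a(x,t)$ is constant, and the densities $\rho_a=-\partial_xh_a$ satisfy $0\le\rho_1\le\cdots\le\rho_n\le\kappa$. With $h_0=0$, class $a$ has the density $\rho_a-\rho_{a-1}$ and the current $\partial_t(h_a-h_{a-1})$.

A Lipschitz function $u$ with $\rho=-\partial_xu\in\DD$ is a {\em weak solution} if $\partial_tu=j(\rho)$ almost everywhere. Then $\partial_t\rho+\partial_xj(\rho)=0$. Fix a reference fugacity $y_0$ and let
\[
S(\rho)=\rho\log\frac{y}{y_0}-\log\frac{G(y)}{G(y_0)},\qquad Q(\rho)=\int_0^\rho S'j'
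\]
be the entropy and its flux, where $y$ is the fugacity of $\rho$. The function $S\ge0$ is the Cram\'er transform of $\nu_{y_0}$. It is continuous and strictly convex on $\DD$. The {\em entropy production} of a weak solution is the distribution
\[
\Pi_u=\partial_tS(\rho)+\partial_xQ(\rho),
\]
which does not depend on $y_0$. If $h_1,\ldots,h_n$ are weak solutions in an open set $U$, define
\begin{equation}\label{IU}
I(h;U)=\sup\Bigl\{\sum_{a=1}^n\langle\Pi_{h_a},\phi_a\rangle\;\Big|\;\phi_a\in C_c^\infty(U),\ \phi_a\ge0,\ \sum_a\phi_a\le1\Bigr\}.
\end{equation}
For a path $h$ we set $I(h)=I(h;\T\times(0,1))$ if all $h_a$ are weak solutions, and $I(h)=\infty$ otherwise. When $I(h)<\infty$, the Riesz theorem shows that each $\Pi_{h_a}$ is a Radon measure, and
\begin{equation}\label{Im}
I(h)=\mathfrak m(\T\times(0,1)),\qquad \mathfrak m=\Pi_{h_1}^+\vee\cdots\vee\Pi_{h_n}^+ .
\end{equation}
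Here $\mathfrak m$ is the least measure dominating the positive parts $\Pi^+_{h_a}$. For $n=1$ this is the functional of Jensen and Varadhan.

\section{Case of a single discontinuity}\label{sec4}

The simplest weak solutions are the {\em plane waves} $\ell_\rho(x,t)=j(\rho)t-\rho x$. A {\em traveling wave} of velocity $v$ is a continuous function that equals, up to constants, $\ell_{\rho_-}$ to the left and $\ell_{\rho_+}$ to the right of a line of velocity $v$. Continuity means
\[
F(\rho_-)=F(\rho_+)=:J,\qquad F(\rho)=j(\rho)-v\rho .
\]
We call it a shock if $\rho_-<\rho_+$ and an {\em anti-shock} if $\rho_->\rho_+$. Its entropy production is carried by the line, and per unit time equals
\begin{equation}\label{Sig}
\Sigma=Q(\rho_+)-Q(\rho_-)-v\bigl(S(\rho_+)-S(\rho_-)\bigr)
=\int_{\rho_+}^{\rho_-}(F(\rho)-J)S''(\rho)\,d\rho .
\end{equation}
This is positive precisely for anti-shocks. For the $U_q(A^{(1)}_n)$ ZRP, (\ref{rj}) gives
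\[
\Sigma=\sum_{k\ge1}\frac{k\mu^{k-1}-v(1-\mu^k)}{k(1-q^k)}\,(y_-^k-y_+^k)-J\log\frac{y_-}{y_+}.
\]
The order among the classes strongly restricts what can happen along an anti-shock.

\begin{lemma}\label{le:class}
Consider traveling waves across a common line whose densities are ordered. If one of them is an anti-shock $(\rho_-,\rho_+)$, then each of the others either has the same two densities, or is a plane wave of density $\rho\le\rho_+$ or $\rho\ge\rho_-$.
\end{lemma}

\begin{proof}
Let $\rho'_\pm\ge\rho_\pm$. Then $F(\rho'_+)=F(\rho'_-)\le J$. By strict concavity, either $\rho'_+=\rho_+$, which forces $\rho'_-=\rho_-$, or $\rho'_+\ge\rho_-$, which forces $\rho'_+=\rho'_-$. The case $\rho'_\pm\le\rho_\pm$ is symmetric.
\end{proof}

\section{Large deviations: Results in general case}\label{sec5}

\begin{theorem}\label{th:local}
Assume (A1)--(A3). For every $n\ge1$ and every path $h$,
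\[
\lim_{\eps\to0}\liminf_{L\to\infty}\frac1L\log\PP(\|H^L-h\|\le\eps)
=\lim_{\eps\to0}\limsup_{L\to\infty}\frac1L\log\PP(\|H^L-h\|\le\eps)=-I(h).
\]
In particular this holds for the $U_q(A^{(1)}_n)$ ZRP (\ref{rate}) for all $0<q,\mu<1$.
\end{theorem}

The proof occupies Sections \ref{ss:pre}--\ref{ss:lower}. Extend $I$ by $\infty$ to bounded functions that are not paths.

\begin{theorem}\label{th:full}
Assume in addition $\kappa<\infty$. Then $H^L$ satisfies the large deviation principle in the supremum norm with speed $L$ and the good rate function $I$. That is, for every measurable set $\mathcal A$ with interior $\mathcal A^\circ$ and closure $\overline{\mathcal A}$,
\[
-\inf_{\mathcal A^\circ}I\le\liminf_{L\to\infty}\frac1L\log\PP(H^L\in\mathcal A)
\le\limsup_{L\to\infty}\frac1L\log\PP(H^L\in\mathcal A)\le-\inf_{\overline{\mathcal A}}I .
\]
\end{theorem}

This is proved in Section \ref{ss:full}. For Example \ref{ex:models} (ii) with $n=1$ it is the Jensen--Varadhan conjecture for ASEP on a ring.

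\begin{example}
Let $n=2$, and let $(\rho_-,\rho_+)$ be an anti-shock of velocity $v$. Take two proper arcs $A_1\subset A_2$ of $\T$ moving with the velocity $v$. Let $\rho_a=\rho_-$ on $A_a$ and $\rho_a=\rho_+$ elsewhere, so that the second class particles fill $A_2\setminus A_1$. Each $\rho_a$ has a shock at the left end of $A_a$ and an anti-shock at the right end. Thus $I=\Sigma$ if the right ends coincide, and $I=2\Sigma$ otherwise. A block of second class particles can trail the first class block at no extra cost, but it cannot lead it for free.
\end{example}

\section{Derivation of main results}\label{sec6}

\subsection{Preliminary}\label{ss:pre}
Fix a positive bound $K\in\DD$ on the densities of $h$. Let $V_0=\max_{[0,K]}|j'|$, and let $\Sigma_K<\infty$ bound (\ref{Sig}) for densities in $[0,K]$. All lengths, times and heights are now rescaled by $L$, and rounding errors $O(1/L)$ are omitted. The letter $C$ denotes constants independent of $L$ and of the small parameters. The Hopf--Lax solution with initial value $f$ is written $\HL f$, see (\ref{HL}).

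Let $R=[x_1,x_2]\times[t_1,t_2]$ be a rectangle of height $\tau=t_2-t_1$. Its marks are those at its interior sites at times in $(t_1,t_2]$. A {\em solution in $R$} is a trajectory of single class heights on $R$ whose interior values change according to these marks. The values on the two vertical sides are unrestricted. We say that
\begin{center}
$R$ {\em carries $u$ within $\eps$} if some solution in $R$ stays within $\eps$ of $u$ on $R$.
\end{center}
This event depends only on the marks of $R$. It passes to subrectangles and is not affected by adding a constant to $u$. Rectangles with disjoint interiors have independent marks.

A {\em chain} is a sequence of marks of $R$ at increasing times, located at consecutive sites going right or going left. Let $LD(R)-2$ be the largest number of marks in a chain. Let $LN(R)$ be the maximum over the sites of the sum of $\|\gamma\|$ over the marks of $R$ at that site. A given sequence of $k$ sites contains a chain with probability at most $(|\Lambda|\tau L)^k/k!$. This and the exponential moment in (A1) give
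\begin{equation}\label{DN}
\PP(D(R)>b)\le e^{-Lb\log(b/e|\Lambda|\tau)+o(L)},\qquad
\PP(N(R)>b)\le e^{-L(\lambda b-C\tau)+o(L)}.
\end{equation}

By (A1), an inequality between two solutions can start to fail at a site only at a mark, and only if it already fails at a neighbor. Tracing a failure back in time produces a chain. Hence, if $R$ carries $u$ within $\eps$ and $D(R)\le b$, then {\em every} solution $H$ in $R$ satisfies
\begin{equation}\label{comp}
\pm(H-u)(x,t)\le\max_{|x'-x|\le b}\pm(H-u)(x',t_1)+2\eps
\qquad(x_1+b\le x\le x_2-b).
\end{equation}

We also need the static estimate that follows from Cram\'er's theorem and the monotonicity of heights in $x$ \cite{DeZ}. Let $f$ be Lipschitz on an interval with $-f'\in\DD$. Under the product of $\nu_{y_0}$, with the heights matched at one end,
\begin{equation}\label{static}
\frac1L\log\PP(\sup|H-f|\le\eps)\longrightarrow-\int S(-f')\,dx
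\end{equation}
when $L\to\infty$ (as upper or lower limit) and then $\eps\to0$.

\begin{lemma}\label{le:typ}
(a) Given $\rho\in\DD$ and $A,\eps>0$, there is $c>0$ such that a rectangle of any height $\tau$ and width $A\tau$ carries $\ell_\rho$ within $\eps\tau$ with probability at least $1-e^{-c\tau L}$ for large $L$.

(b) Let $f$ be Lipschitz with $-f'\in\DD$. For any rectangle $R\subset\R\times[0,\infty)$ and $\eps>0$, it is exponentially unlikely that $R$ fails to carry $\HL f$ within $\eps$.
\end{lemma}

\begin{proof}
(a) By scaling take $\tau=1$. Embed the rectangle in a ring of $O(L)$ sites and run the stationary process of density $\rho$. At a fixed time the height has slope $-\rho$ up to a small uniform error, outside an exponentially unlikely event. In microscopic units,
\[
\sum_x(H(x,t)-H(x,0))=\int_0^t\sum_xj_x\,dt'+\text{martingale},
\]
where $j_x=\sum_\gamma\Lambda(\gamma)\gamma(\sigma_x,\sigma_{x+1})$ is bounded. For $t\le L$ the martingale exceeds $\eps L^2$ in absolute value with probability at most $e^{-cL^2}$. Jensen's inequality in time and stationarity give
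\[
\EE\exp\Bigl(\frac\theta t\int_0^t\sum_x(j_x-j(\rho))\,dt'\Bigr)
\le\EE\exp\Bigl(\theta\sum_x(j_x-j(\rho))\Bigr)\le e^{C\theta^2L}.
\]
So the mean height grows at the rate $j(\rho)$, again up to a small error outside an exponentially unlikely event. Apply this at finitely many times, and use the bound (\ref{DN}) on $N$ in between.

(b) Run the process on $\Z$ from a discretization of $f$. Let $\phi$ be $C^1$ with $-\partial_x\phi\in\DD$ and $\partial_t\phi\le j(-\partial_x\phi)$. Cover a large bounded region by boxes of height $s$ and width $3Vs$ whose middle thirds form a tiling. Here $V$ is so large that $D>Vs$ is exponentially unlikely for each box. For each box there is a plane wave $\ell$, shifted by a constant, with $\phi=\ell+o(s)$ on the bottom and $\phi\le\ell+o(s)$ throughout. By (a) we may assume that the box carries $\ell$ within $s^2$. By (\ref{comp}) the supremum of $\phi-H$, taken over an interval shrinking at the speed $V$, grows by $o(s)$ in each time step. Thus on $R$ the difference $\phi-H$ exceeds its initial supremum by an arbitrarily small amount. The same holds for $H-\phi$ if $\partial_t\phi\ge j(-\partial_x\phi)$.

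Apply the first statement to a mollification of $\HL f$, which satisfies the required inequality because $j$ is concave. Apply the second to the $C^1$ solutions $f(x')+d(x-x',t+\delta)$, with $d$ as in (\ref{HL}). These lie above $f-C\delta$ at $t=0$, and for small $\delta$ the minimum of finitely many of them approximates $\HL f$ on $R$.
\end{proof}

\subsection{Upper bound}\label{ss:upper}
Let $u$ be a weak solution with density $\rho\in[0,K]$. For almost every rectangle $R=[x_1,x_2]\times[t,t+\tau]$ we can define
\[
\Pi_u[R]=\int_{x_1}^{x_2}\bigl(S(\rho(x,t+\tau))-S(\rho(x,t))\bigr)dx
+\int_t^{t+\tau}\bigl(Q(\rho(x_2,s))-Q(\rho(x_1,s))\bigr)ds .
\]
As a function of the position of $R$, this is the convolution of $\Pi_u$ with the indicator of a rectangle. Given $V$, set
\[
\omega_\tau(x,t)=\frac1\tau\sum_{s=0,\tau}\int_{-V\tau}^{V\tau}|\rho(x+x',t+s)-\rho(x,t)|\,dx'
+\frac1\tau\int_0^\tau|\rho(x,t+s)-\rho(x,t)|\,ds .
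\]
It is bounded, and tends to $0$ in $L^1_{\rm loc}$ as $\tau\to0$ by the continuity of translations.

\begin{lemma}\label{le:rect}
For every $\eta\in(0,1)$ there are $V$ and a bounded function $\varpi\ge0$ with $\varpi(0+)=\varpi(0)=0$ such that, for almost every $R$ with $x_2-x_1>2V\tau$,
\begin{align*}
&\lim_{\eps\to0}\limsup_{L\to\infty}\frac1L\log\PP(R\text{ carries }u\text{ within }\eps)\\
&\qquad\le-(1-\eta)\Pi_u[R]+\tau\varpi\bigl(\omega_\tau(x_1,t)+\omega_\tau(x_2,t)\bigr).
\end{align*}
\end{lemma}

\begin{proof}
We may assume $t=0$ and $\Pi_u[R]>0$. Put $\varrho_i=\rho(x_i,0)$. Attach a rectangle $R'$ of the same height to the right of $R$, and close the two into a ring. On the bottom of $R'$ choose a smooth density that passes from $\varrho_2$ to $\varrho_1$ and is constant near both ends. If it varies slowly enough and the constant parts are long enough, its evolution $u'$ is classical up to time $\tau$ and is a plane wave within distance $V\tau$ of the ends. Consequently the integral of $S$ across $R'$ increases by $\tau(Q(\varrho_2)-Q(\varrho_1))$ from bottom to top.

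Run the stationary process with fugacity $y_0$ on this ring. For $b\ge V\tau$ consider three independent events.
\begin{itemize}
\item The initial height is within $\eps$ of the profile formed by $u$ and $u'$.
\item $R'$ carries $u'$ within $\eps$, and $D(R')\le V\tau$.
\item $\mathcal C_b$: $R$ carries $u$ within $\eps$, and $D(R)\le b$.
\end{itemize}
The first has the exponent given by (\ref{static}). The second has probability tending to $1$ when $V$ is large. On the intersection, (\ref{comp}) shows that the height at time $\tau$ is within $C\eps$ of $u$ on $[x_1+b,x_2-b]$, and within $C\eps$ of $u'$ outside the two end zones of length $V\tau$ in $R'$. At time $\tau$ the configuration again has the product law, so (\ref{static}) bounds the probability of the intersection from above.

Let $\theta_b$ denote $-\lim_{\eps}\limsup_LL^{-1}\log\PP(\mathcal C_b)$. Ignoring the two gaps around $x_1$ and $x_2$, we get
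\begin{equation}\label{crude}
\theta_b\ge\Pi_u[R]-C_0b ,
\end{equation}
where $C_0$ depends on $K$ but not on $V\ge1$.

For $b=V\tau$ we take the gaps into account. The heights at the two ends of the gap around $x_i$ are known, so its mean density at time $\tau$ is $\varrho_i+O(\omega_\tau(x_i,0)+\eps/\tau)$. By Cram\'er's theorem the gap contributes $2V\tau$ times the value of $S$ at this density. Since $S$ and $Q$ are uniformly continuous on compact sets, we obtain
\[
\theta_{V\tau}\ge\Pi_u[R]-\tau\varpi\bigl(\omega_\tau(x_1,0)+\omega_\tau(x_2,0)\bigr).
\]

There remain the finitely many cases $b/2<D(R)\le b$ with $b=2^kV\tau$, $k\ge1$. Choose $V$ so that $\log(V/e|\Lambda|)\ge2C_0/\eta$. By (\ref{crude}) and (\ref{DN}) each case has an exponent of at least $\max(\Pi_u[R]-C_0b,\,C_0b/\eta)\ge(1-\eta)\Pi_u[R]$.
\end{proof}

\begin{proposition}\label{pr:upper}
Let $h_1,\ldots,h_n$ be weak solutions in an open set $U\subset\T\times(0,1)$, and let $\theta<I(h;U)$. Then there are $\eps>0$, labels $a_k$, and finitely many rectangles $R_k\subset U$ with disjoint interiors, such that for large $L$
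\[
\PP(R_k\text{ carries }h_{a_k}\text{ within }\eps\text{ for all }k)\le e^{-\theta L}.
\]
\end{proposition}

\begin{proof}
Choose $\phi_a$ as in (\ref{IU}) and $\eta$ such that $(1-\eta)\sum_a\langle\Pi_{h_a},\phi_a\rangle>\theta$. Let $R_z=z+[0,r]\times[0,\tau]$ with $1/r\in\Z$. Let $-E_a(z)$ be the right hand side in Lemma \ref{le:rect} for $h_a$ and $R_z$. When $\tau\to0$ and then $r\to0$,
\[
\frac1{r\tau}\int\sum_a\phi_a(z)E_a(z)\,dz\longrightarrow(1-\eta)\sum_a\langle\Pi_{h_a},\phi_a\rangle ,
\]
because the terms containing $\varpi$ vanish in the first limit. The left hand side is the average, over the translates of the grid $r\Z\times\tau\Z$, of the sum of $\sum_a\phi_aE_a$ over the grid. So this sum exceeds $\theta$ for some translate at which Lemma \ref{le:rect} applies. Now $\sum_a\phi_aE_a\le\max(0,E_1,\ldots,E_n)$. Keep the rectangles for which $\sum_a\phi_aE_a>0$, assign to each a maximizing label, and use independence.
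\end{proof}

If $\|H^L-h\|\le\eps$, then every rectangle carries every $h_a$ within $\eps+o(1)$. So Proposition \ref{pr:upper} proves the upper bound in Theorem \ref{th:local} when all $h_a$ are weak solutions.

Suppose that some $h_a$ is not a weak solution. Fix $V>e|\Lambda|$. There are $c>0$, $\rho\in\DD$ and a set of positive measure on which
\[
|\partial_th_a-j(\rho)|\ge c,\qquad|\rho_a-\rho|\le c/(100V).
\]
By the theorems of Rademacher and Egorov we may assume that $h_a$ is uniformly differentiable at the points of this set. For small $r$ the set meets at least $c'r^{-2}$ disjoint boxes of height $r$ and width $3Vr$. Suppose such a box carries $h_a$ within $r^2$. By (\ref{comp}), it cannot both carry $\ell_\rho$ within $cr/10$ and have $D\le Vr$. By Lemma \ref{le:typ} (a) and (\ref{DN}), this has probability at most $e^{-c''rL}$ with $c''$ independent of $r$. By independence the upper limit in Theorem \ref{th:local} is at most $-c'c''/r$ for every small $r$. Hence it is $-\infty$.

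\subsection{Planting anti-shocks}\label{ss:plant}

\begin{lemma}\label{le:anti}
Let $u$ be an anti-shock whose line crosses the rectangle $R$ of height $\tau$ from bottom to top. For every $\eps>0$,
\[
\PP(R\text{ carries }u\text{ within }\eps)\ge e^{-L\Sigma\tau-o(L)} .
\]
\end{lemma}

\begin{proof}
Extend $u$ to a weak solution on a long ring by letting the density return slowly and smoothly from $\rho_+$ to $\rho_-$. We can arrange that it is classical for $0\le t\le\tau$ away from the line. Put $\mathcal S(t)=\int S(\rho(x,t))dx$, so that $\mathcal S(\tau)-\mathcal S(0)=\Sigma\tau$. The rotated function $\hat u(x,t)=-u(-x,\tau-t)$ has a shock in place of the anti-shock, so it is a Hopf--Lax solution.

By (\ref{static}), Lemma \ref{le:typ} (b) and (\ref{comp}), the stationary process with fugacity $y_0$ stays within $\eps'$ of $\hat u$ with probability at least $e^{-L\mathcal S(\tau)-o(L)}$. By (A2) it stays within $2\eps'$ of $u$ with at least the same probability. The latter event implies two independent events: the initial height is within $2\eps'$ of $u(\cdot,0)$, and $R$ carries $u$ within $2\eps'\le\eps$. Divide by the probability of the first, use (\ref{static}), and let $\eps'\to0$.
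\end{proof}

Let $Z_1,\ldots,Z_l\subset\T\times[0,1]$ be rectangles with disjoint interiors, each crossed from bottom to top by an anti-shock $u_k$ with densities in $[0,K]$. Let $\Pi_0$ be the sum of the measures $\Pi_{u_k}$ restricted to $Z_k$, and $|\Pi_0|$ its mass. Let $E_\eps$ be the event that each $Z_k$ carries $u_k$ within $\eps$, and put $\PP_\eps=\PP(\,\cdot\,|E_\eps)$. By Lemma \ref{le:anti} and independence,
\begin{equation}\label{plant}
\PP(E_\eps)\ge e^{-L|\Pi_0|-o(L)} .
\end{equation}
The next lemma says that this conditioning has no side effects away from the lines.

\begin{lemma}\label{le:cond}
Let $\mathcal B$ depend only on the marks of a rectangle $R$, and suppose that $\PP(\mathcal B)\le e^{-cL}$ with $c>\Pi_0(R)$. Then $\PP_\eps(\mathcal B)\to0$ for every sufficiently small $\eps$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pr:upper} to $u_k$ in the interior of $Z_k$ with $R$ removed. For any $\eta>0$ and small $\eps$, the event $E_\eps$ implies an event that is independent of $\mathcal B$ and has probability at most $\exp(-L(|\Pi_0|-\Pi_0(R)-\eta))$. Take $\eta<c-\Pi_0(R)$ and compare with (\ref{plant}).
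\end{proof}

From now on fix an integer $V>V_0$ with $V\log(V/e|\Lambda|)>\Sigma_K$, and fix $M$ with $\lambda M-C>\Sigma_K$, where $C$ is the constant in (\ref{DN}). By Lemma \ref{le:cond}, a rectangle of height $\tau$ with $\Pi_0(R)\le\Sigma_K\tau$ satisfies
\begin{equation}\label{slow}
D(R)\le V\tau,\qquad N(R)\le M\tau
\end{equation}
with $\PP_\eps$-probability tending to $1$, for small $\eps$.

The following lemma is the reason why the cost is a least upper bound and not a sum.

\begin{lemma}\label{le:flat}
Let $Z=[x_0-10Vr,x_0+10Vr]\times[t_0,t_0+r]$ be one of the $Z_k$. Let $u$ be its anti-shock, with densities $\rho_\pm$, and assume that its line stays within $Vr$ of $x_0$. Let $\rho\le\rho_+$ or $\rho\ge\rho_-$, and let $\eps_0>0$. For every sufficiently small $\eps$, with $\PP_\eps$-probability tending to $1$, the part $|x-x_0|\le8Vr$ of $Z$ carries $\ell_\rho$ within $\eps_0$.
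\end{lemma}

\begin{proof}
Translate so that $t_0=0$ and the line is $x=vt$. Let $H$ and $\tilde H$ be the solutions in $Z$ with frozen vertical sides, started from ordered configurations with the profiles $u(\cdot,0)$ and $\ell_\rho(\cdot,0)$. The order persists. So $\tilde H-H$ is nonincreasing in $x$ if $\rho\ge\rho_-$, and nondecreasing in $x$ if $\rho\le\rho_+$. By (\ref{slow}) and (\ref{comp}), $|H-u|\le3\eps$ for $|x-x_0|\le9Vr$.

Cut $Z$ into slabs of a small height $s$ at the times $t_k=ks$. We may assume (\ref{slow}) for each slab. We compare $\tilde H$ with the functions
\[
\phi(x,t)=F(\rho)t-\Xi(x-vt).
\]
Here $\Xi$ is smooth, $\Xi(0)=0$, $\Xi'=\rho^\circ$ on $[-4Vs,4Vs]$, $\Xi'=\rho$ outside $[-5Vs,5Vs]$, and $\Xi'$ lies between $\rho$ and $\rho^\circ$ everywhere. Then $|\phi-\ell_\rho|\le Cs$ and
\[
\partial_t\phi-j(-\partial_x\phi)=F(\rho)-F(\Xi').
\]

{\em Lower bound on $\tilde H$.} Take $\rho^\circ=\rho_+$ if $\rho\ge\rho_-$, and $\rho^\circ=\rho_-$ if $\rho\le\rho_+$. By concavity $F(\Xi')\ge F(\rho)$. Hence the Hopf--Lax solution started from $\phi(\cdot,t_k)$ at time $t_k$ lies above $\phi$. The two parts $\pm(x-vt_k)\ge2Vs$ of the $k$th slab avoid the line. By Lemmas \ref{le:typ} (b) and \ref{le:cond} we may assume that they carry this solution within $s^2$. Let $e_k$ be the supremum of $(\phi-\tilde H)(x,t_k)$ over $|x-x_0|\le10Vr-Vt_k$. On the next such interval, (\ref{comp}) gives
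\begin{equation}\label{step}
(\phi-\tilde H)(x,t_{k+1})\le e_k+2s^2\qquad\text{if }|x-vt_k|\ge3Vs .
\end{equation}
On the remaining interval $|x-vt_k|\le3Vs$, the function $\phi(\cdot,t_{k+1})$ has the slope $-\rho^\circ$. Write
\[
\phi-\tilde H=(\phi-u)+(u-H)+(H-\tilde H).
\]
The first and last terms are both nondecreasing in $x$ there if $\rho\ge\rho_-$, and both nonincreasing if $\rho\le\rho_+$. So the supremum over this interval is attained at an endpoint, up to $6\eps$. Thus $e_{k+1}\le e_k+2s^2+6\eps$.

{\em Upper bound on $\tilde H$.} Take $\rho^\circ=0$ if $\rho\le\rho_+$, and $\rho^\circ\ge\rho$ if $\rho\ge\rho_-$. Now $F(\Xi')\le F(\rho)$, and (\ref{step}) holds with $\tilde H-\phi$ in place of $\phi-\tilde H$, also in the definition of $e_k$. It remains to treat the middle interval.
\begin{itemize}
\item If $\rho\le\rho_+$, then $\tilde H-\phi$ is nonincreasing in $x$ there.
\item If $\rho\ge\rho_-$ and $\kappa<\infty$, choose $\rho^\circ=\kappa$. Then $\tilde H-\phi$ is nondecreasing in $x$ there.
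\item If $\rho\ge\rho_-$ and $\kappa=\infty$, then $j$ is bounded and strictly concave on $[0,\infty)$, hence increasing, and so $v>0$. Choose $\rho^\circ$ with $F(\rho)+v\rho^\circ\ge M$. During the slab $\phi$ grows by at least $Ms$ on the middle interval, while $\tilde H$ grows by at most $Ms$.
\end{itemize}
In each case $e_{k+1}\le e_k+2s^2$.

Summing over $k$ and using the bound on $N$ between the times $t_k$, we get $|\tilde H-\ell_\rho|\le Cs+6r\eps/s$ for $|x-x_0|\le8Vr$. Choose first $s$ and then $\eps$ small.
\end{proof}

\subsection{Lower bound}\label{ss:lower}
Let $I(h)<\infty$, and let $\mathfrak m$ be as in (\ref{Im}). Given $\eps>0$, take $\delta$ from Lemma \ref{le:reg}.

{\em Step 1: finitely many curves.} By a curve we mean the graph of a $V$-Lipschitz map $X:[0,1]\to\T$. Remove, one after another, curves of remaining $\mathfrak m$-mass greater than $\eps\delta$. Since $\mathfrak m$ is finite, this stops after some $X_1,\ldots,X_p$. The restriction $\mathfrak m'$ of $\mathfrak m$ to their complement gives mass at most $\eps\delta$ to every curve. The set of curves is compact and $\mathfrak m'$ is outer regular. Hence, for small $r$,
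\begin{equation}\label{tube}
\mathfrak m'(\text{the }10Vr\text{-neighborhood of any curve})\le2\eps\delta .
\end{equation}

{\em Step 2: good slabs.} Let $1/(Vr)$ be an integer, and cut $\T\times[0,1]$ into slabs of height $r$. For a time $t_0$ in a slab, and each of the distinct points $x_0$ among $X_1(t_0),\ldots,X_p(t_0)$, call the part $|x-x_0|\le10Vr$ of the slab a {\em zone}. Call the slab {\em good} if it contains a time $t_0$ for which the zones are disjoint and each zone $Z$ has the following property. There are traveling waves $u_1,\ldots,u_n$ with ordered densities in $[0,K]$, across a common line through $(x_0,t_0)$ of speed at most $V$, such that
\begin{equation}\label{good}
\sup_Z|h_a-u_a|\le\eps r,\qquad
\Pi_{u_a}^+(Z)\le\mathfrak m(Z^\circ)+\frac{\eps r}{p}\qquad(1\le a\le n).
\end{equation}

For almost every $t_0$, the slab containing $t_0$ is good for all small $r$. Indeed, the zones are disjoint for small $r$. Along any sequence $r\to0$, Lemma \ref{le:blow} gives a subsequence on which the blow-ups of $h_1,\ldots,h_n$ at $(x_0,t_0)$ converge to traveling waves across the tangent line of a curve through that point. Their densities are ordered. The entropy productions converge as distributions, and the positive part is lower semicontinuous on open sets. This gives (\ref{good}) along the subsequence, and the claim follows.

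By dominated convergence, the bad slabs have total height at most $\eps$ when $r$ is small. Fix such an $r$ satisfying (\ref{tube}), and fix the zones and waves of each good slab.

{\em Step 3: conditioning.} By Lemma \ref{le:class} the waves of a zone contain at most one anti-shock, up to additive constants. Let $Z_1,\ldots,Z_l$ be the zones that contain one, and condition on $E_{\eps'}$ for a very small $\eps'$. By (\ref{good}),
\begin{equation}\label{cost}
|\Pi_0|\le I(h)+\eps .
\end{equation}
Cut each slab into cells $B$ of width $Vr$. Let $B'$ and $B''$ be the concentric rectangles of the same height and of the widths $3Vr$ and $5Vr$. We claim that, with $\PP_{\eps'}$-probability tending to $1$, every $B'$ satisfies $D(B')\le Vr$ and carries every $h_a$ within
\begin{equation}\label{eB}
e(B)=\begin{cases}
2\eps r+C\delta^{-1}\mathfrak m'((B'')^\circ)&\text{in a good slab},\\
Cr&\text{in a bad slab}.
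\end{cases}
\end{equation}
Only finitely many events are involved, so one choice of $\eps'$ serves for all. The bound on $D$ follows from (\ref{slow}), as $B'$ meets at most one planted line of its slab. For (\ref{eB}) there are two cases.

Suppose first that the slab is good and that $B''$ meets the part $|x-x_0|\le2Vr$ of a zone $Z$. Then $B'$ lies in the part $|x-x_0|\le8Vr$ of $Z$. If $Z$ has no anti-shock, the $u_a$ are Hopf--Lax solutions and $\Pi_0(Z)=0$. So $Z$ carries them within $\eps r$ by Lemmas \ref{le:typ} (b) and \ref{le:cond}. If $Z$ has an anti-shock, then by Lemma \ref{le:class} each $u_a$ is either this anti-shock or a plane wave covered by Lemma \ref{le:flat}. Again $B'$ carries $u_a$ within $\eps r$. By (\ref{good}) it carries $h_a$ within $2\eps r$.

In the remaining case $\Pi_0(B')=0$. By Lemmas \ref{le:typ} (b) and \ref{le:cond}, $B'$ carries within $\eps r$ the Hopf--Lax solution started from $h_a$ at the bottom of the slab. This solution always differs from $h_a$ by at most $Cr$, which settles the bad slabs. In a good slab $B''$ avoids $X_1,\ldots,X_p$, so $\mathfrak m=\mathfrak m'$ there. If $\mathfrak m'((B'')^\circ)\le\delta r$, the difference is at most $\eps r$ on $B'$ by Lemma \ref{le:reg}. Otherwise $Cr\le C\delta^{-1}\mathfrak m'((B'')^\circ)$. This proves the claim.

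{\em Step 4: conclusion.} On the event of the claim apply (\ref{comp}) to $H^L_a$ in each $B'$. The supremum of $|H^L_a-h_a|$ on $B$ exceeds its supremum on the three nearest cells of the preceding slab by at most $2e(B)$. Therefore $\|H^L-h\|$ is bounded by the initial error plus the largest sum of $2e(B)$ along a sequence of cells, one in each slab, with consecutive cells touching. The corresponding $B''$ lie in the $10Vr$-neighborhood of a curve. By (\ref{tube}) and (\ref{eB}) the sum is at most $C\eps$, where $C$ does not depend on $\eps$, $\delta$ or $r$. With (\ref{plant}) and (\ref{cost}) we conclude that
\[
\PP\bigl(\|H^L-h\|\le(C+1)\eps\bigr)\ge\tfrac12\PP(E_{\eps'})\ge e^{-L(I(h)+\eps)-o(L)} .
\]
Letting $\eps\to0$ completes the proof of Theorem \ref{th:local}.

\subsection{Proof of Theorem \ref{th:full}}\label{ss:full}
Put $C_1=1+\sum_\gamma\Lambda(\gamma)\|\gamma\|$. Let $\mathcal K$ be the compact set of paths that are $C_1$-Lipschitz in time. It contains every path with $I<\infty$.

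For $\delta>0$, call a site quiet if the sum of $\|\gamma\|$ over its marks is at most $C_1\delta L$ in each macroscopic time interval $[k\delta,(k+1)\delta]$ that meets $[0,1]$. The sites are quiet independently, with probability tending to $1$. So with probability at least $1-e^{-cL^2}$ every $\delta L$ consecutive sites include a quiet one. Since heights are $\kappa$-Lipschitz in space, on this event
\[
|H^L_a(x,t)-H^L_a(x,t')|\le C_1|t-t'|+C\delta\qquad\text{for all }x,t,t' .
\]
By the Arzel\`a--Ascoli argument it follows that, for every $\eps>0$, the distance from $H^L$ to $\mathcal K$ exceeds $\eps$ with probability at most $e^{-c(\eps)L^2}$.

Given a closed set, cover its intersection with $\mathcal K$ by finitely many open balls in which the upper estimate of Theorem \ref{th:local} holds up to a small error. The rest of the closed set lies at a positive distance from $\mathcal K$. This proves the upper bound. The lower bound is immediate from Theorem \ref{th:local}. That theorem also shows that $I$ is lower semicontinuous on $\mathcal K$, so its level sets are compact. \qed

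\section{Discussion}\label{sec7}

We have shown that the Euler scale large deviations of the $U_q(A^{(1)}_n)$ ZRP at bounded densities are governed by the least upper bound (\ref{Im}) of $n$ entropy productions. The matrix product stationary state never entered. The single class product measure, monotonicity and time reversal were enough, which is why the result extends to the multispecies ASEP and to non-integrable ZRPs.

Three questions remain. First, when $\kappa=\infty$, blocking one site creates a condensate at a cost of order $L$, cf.\ \cite{CGP}. A full large deviation principle must include such histories. With several classes, several blocked sites can hide at one macroscopic point, so (\ref{Im}) may need a correction there. Second, the left moving dynamics $H_-$ of \cite{KM} has unbounded rates and is not covered by (A1). Third, one expects the large deviation functional of the stationary state to be the quasi-potential of $I$. Establishing this would give a dynamical route to the asymptotics of the two variable partition function asked for in \cite{KM}.

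\appendix
\section{Lemmas on the scalar conservation law}\label{app}

All densities in this appendix lie in $[0,K]$. For $f$ with $-f'\in[0,K]$ set
\begin{equation}\label{HL}
d(x,t)=\max_{0\le\rho\le K}\ell_\rho(x,t),\qquad
\HL f(x,t)=\min_{x'}\bigl(f(x')+d(x-x',t)\bigr).
\end{equation}
For $t>0$ the maximizing $\rho$ is unique, so $d$ is $C^1$ there and $\nabla d=\nabla\ell_\rho$. Every weak solution on a convex set satisfies $u(z)-u(z')\le d(z-z')$.

We use the following classical facts \cite{D,E}. The function $\HL f$ is the viscosity solution of $\partial_tu=j(-\partial_xu)$ with initial value $f$, and it does not depend on $K$. It is a weak solution with $\Pi\le0$, and the minimum may be restricted to $|x-x'|\le V_0t$. It lies above the $C^1$ subsolutions and below the $C^1$ supersolutions with the same initial value. A Lipschitz viscosity solution in an open set is given by (\ref{HL}) in each backward triangle of slope $V_0$ contained in that set.

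Since $S'$ increases strictly and $j'$ decreases strictly, Chebyshev's integral inequality gives, for $\rho\ne\rho'$,
\[
(\rho-\rho')(Q(\rho)-Q(\rho'))<(S(\rho)-S(\rho'))(j(\rho)-j(\rho')).
\]
Hence for a probability measure on $[0,K]$,
\begin{equation}\label{cov}
\mathrm{Cov}(\rho,Q)\le\mathrm{Cov}(S,j),\quad\text{with equality only for a point mass.}
\end{equation}
Part (a) of the next lemma is Tartar's argument \cite{T}. Part (b) is due to Panov \cite{Pa} and De Lellis, Otto and Westdickenberg \cite{DOW2}. We recall the proofs because $S'$ is unbounded here.

\begin{lemma}\label{le:cc}
(a) Let weak solutions $u_k$ converge locally uniformly to $u$ in an open set, with $\Pi_{u_k}^+$ locally bounded in mass. Then the densities converge in $L^1_{\rm loc}$, $u$ is a weak solution, and $\Pi_{u_k}\to\Pi_u$.

(b) A weak solution with $\Pi_u\le0$ in an open set is a viscosity solution there.
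\end{lemma}

\begin{proof}
(a) Testing against cutoff functions shows that $|\Pi_{u_k}|$ is locally bounded in mass. The $\Pi_{u_k}$ are also bounded in $W^{-1,\infty}$, hence precompact in $H^{-1}_{\rm loc}$ by Murat's lemma. The div-curl lemma \cite{T,D} gives equality in (\ref{cov}) for the Young measure of the densities. So this measure is a point mass almost everywhere.

(b) Mollifications of $u$ are classical subsolutions by concavity, so $u$ is a viscosity subsolution. Let $u-\phi$ have a strict local minimum $0$ at $z_0$, with $\phi\in C^1$. Near $z_0$ put $\zeta=(\delta-u+\phi)_+$. On $\{\zeta>0\}$ we have $\nabla\zeta=(\partial_x\phi+\rho,\ \partial_t\phi-j(\rho))$. Let $\langle\cdot\rangle$ be a limit, as $\delta\to0$, of the distribution of $\rho$ on this set. From $\int\nabla\zeta=0$ we get
\[
\langle\rho\rangle=-\partial_x\phi(z_0),\qquad\langle j\rangle=\partial_t\phi(z_0).
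\]
From $\int(S\partial_t\zeta+Q\partial_x\zeta)\ge0$ we then get $\mathrm{Cov}(\rho,Q)\ge\mathrm{Cov}(S,j)$. By (\ref{cov}) the distribution is a point mass, and $\partial_t\phi=j(-\partial_x\phi)$ at $z_0$.
\end{proof}

\begin{lemma}\label{le:reg}
Let $V>V_0$. For every $\eps>0$ there is $\delta>0$ with the following property for all $r>0$. If $u$ is a weak solution on $\R\times[0,r]$ and $\Pi_u^+(\{|x|<\frac52Vr,\ 0<t<r\})\le\delta r$, then $|u-\HL u(\cdot,0)|\le\eps r$ for $|x|\le\frac32Vr$.
\end{lemma}

\begin{proof}
By scaling take $r=1$. Otherwise there are counterexamples with $\delta\to0$. After subtracting constants a subsequence converges locally uniformly. By Lemma \ref{le:cc} the limit is a viscosity solution in the open rectangle, so it is given by (\ref{HL}) for $|x|\le\frac32V$. This is a contradiction, since $\HL$ is continuous under locally uniform convergence.
\end{proof}

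\begin{lemma}\label{le:blow}
Let $u$ be a weak solution with $\Pi_u^+$ locally finite, and let $X$ be a Lipschitz function of time. For almost every $t_0$ the following holds at $z_0=(X(t_0),t_0)$. Every sequence $r\to0$ has a subsequence along which $r^{-1}(u(z_0+rz)-u(z_0))$ converges locally uniformly to a traveling wave across $x=X'(t_0)t$, and the densities converge in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
For almost every $t_0$, the functions $X(t)$ and $u(X(t),t)$ are differentiable at $t_0$, with derivatives $v$ and $J$ say. Moreover, the $|\Pi_u|$-mass of the ball of radius $r$ around $z_0$, with the graph of $X$ removed, is $o(r)$. This is the density theorem for Radon measures \cite[Theorem 2.56]{AFP}.

Let $w$ be a subsequential limit. By Lemma \ref{le:cc} (a), the densities converge and $w$ is a weak solution with $\Pi_w=0$ off the line $x=vt$. On the line $w=Jt$. By Lemma \ref{le:cc} (b), both $w$ and its rotation $-w(-z)$ are viscosity solutions on each side of the line. We show that $w$ is affine on each side.

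Let $z$ be off the line. By (\ref{HL}) for $w$ and its rotation, there are a nearby earlier point $z_-$ and a nearby later point $z_+$ with
\[
w(z)=w(z_-)+d(z-z_-)=w(z_+)-d(z_+-z).
\]
Near $z$, the function $w$ lies between the $C^1$ functions $w(z_+)-d(z_+-\cdot)$ and $w(z_-)+d(\cdot-z_-)$, which agree at $z$. So $w$ is differentiable at $z$, and its gradient $\nabla d(z-z_-)$ equals $\nabla\ell_{\rho(z)}$ for some $\rho(z)\in[0,K]$. Limits of minimizers $z_-$ are minimizers, so $\rho$ is continuous.

Suppose $0<\rho(z)<K$. Then the segments from $z$ to $z_\pm$ have the velocity $j'(\rho(z))$. The above equalities hold at their intermediate points too, so $\rho$ is constant on them. By continuity $\rho$ is constant along this characteristic for as long as it stays in the half plane. If $j'(\rho(z))\ne v$, the characteristic meets the line at a point $z_1$. When $z_1$ is earlier than $z$, the function $z'\mapsto w(z')+d(z-z')$ on the line has its minimum $w(z)$ at $z_1$. Differentiating gives $j(\rho(z))-v\rho(z)=J$. The same follows by rotation when $z_1$ is later than $z$.

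Thus $\rho(z)$ is $0$ or $K$, or solves one of the equations $j'(\rho)=v$ and $j(\rho)-v\rho=J$. This leaves finitely many values. Being continuous, $\rho$ is constant on each side of the line.
\end{proof}

\end{document}
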